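\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\CH}{CH}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ad}{\mathbf{A}_k}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\QZ}{\QQ/\ZZ}
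\newcommand{\QZl}{\QQ_\ell/\ZZ_\ell}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\fU}{\mathsf{U}}
\newcommand{\fV}{\mathsf{V}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xg}{X_{\bar\eta}}

\title[Obstructions to the Hasse principle: an optimal bound]{An optimal bound for obstructions to the Hasse principle in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
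For a family of varieties parametrised by $\PP^m$ over a number field, we show, under conditions weaker than those of Bright, that only $O(B^{m+1/2})$ members of height at most $B$ have a Brauer--Manin obstruction to the Hasse principle. Transcendental classes are included, and the bound is attained.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth, projective, geometrically integral variety over a number field $k$. Its rational points lie in the set $Y(\Ad)^{\Br}$ of adelic points $(y_v)$ satisfying $\sum_v\inv_v\cA(y_v)=0$ for all $\cA\in\Br Y$. There is a \emph{Brauer--Manin obstruction to the Hasse principle} on $Y$ when this set is empty although $Y(\Ad)$ is not. We ask how often this can happen in a family. Our setting is the following.
\begin{quote}
$(\star)$ $X$ is a smooth, projective, geometrically integral variety over $k$, and $\pi\colon X\to\PP^m_k$ is surjective, with $m\ge1$. The geometric generic fibre $\Xg$ is connected and has torsion-free Picard group.
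\end{quote}
Write $K$ for the function field of $\PP^m_k$, and $U$ for the open set over which $\pi$ is smooth. Let $H$ be the standard height relative to $k$, so that $\PP^m(k)$ has $\asymp B^{m+1}$ points of height at most $B$. Put
\[
N_{\Br}(B)=\#\{P\in U(k): H(P)\le B,\ X_P(\Ad)\ne\emptyset,\ X_P(\Ad)^{\Br}=\emptyset\}.
\]

For some diagonal families, where the Brauer groups of the members can be computed, obstructions are known to be very sparse. Santens \cite{Santens} found that the number of obstructed diagonal quartic surfaces with integer coefficients bounded by $B$ is asymptotic to a multiple of $B^2(\log B)^{33/8}$; see also \cite{GLN,Shaw}. For general families, the best published result that we know is due to Bright \cite{Bright}, building on his work with Browning and Loughran \cite{BBL}. Besides $(\star)$ and local solubility of $X$, he assumes:
\begin{enumerate}
\item[(B1)] $\pi$ is flat;
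\item[(B2)] the fibres over points of codimension $1$ are geometrically integral;
\item[(B3)] those over points of codimension $2$ have a geometrically reduced component;
\item[(B4)] $\Br\bar X=0$, where $\bar X=X\times_k\bar k$;
\item[(B5)] $\H^1(k,\Pic\bar X)=0$, and $\H^2(k,\Pic\PP^m_{\bar k})\to\H^2(k,\Pic\bar X)$ is injective.
\end{enumerate}
He proves that classes coming from $\H^1(K,\Pic\Xg)$ obstruct the Hasse principle on only $O(B^{m+1}/\log B)$ fibres. Under the further hypothesis $\Br\Xg=0$, which excludes K3 surfaces for example, the same bound follows for $N_{\Br}(B)$.

We remove this further hypothesis, weaken the others, and replace the logarithmic saving by the best possible one. In Section~\ref{sec:res} we define a group $A$ of generic classes. It contains both $\H^1(K,\Pic\Xg)$ and $\Br X_\eta/\Br K$, and has specialisation maps $\spec_P\colon A\to\Br X_P/\Br k$. Call a prime divisor $Z\subset X$ \emph{split} if $\pi(Z)$ is a divisor, $Z$ has multiplicity one in $\pi^*\pi(Z)$, and the generic fibre of $Z\to\pi(Z)$ is geometrically integral. Such a divisor gives a residue map $\rho_Z$ on $A$. A class in $\Br X_\eta$ is killed by $\rho_Z$ exactly when its usual residue along $Z$ comes from the function field of $\pi(Z)$. We need only the following condition.
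\begin{quote}
(R) There are split divisors $Z_1,\dots,Z_r$ $(r\ge0)$, with distinct images in $\PP^m$, such that $\bigoplus_i\rho_{Z_i}$ is injective on $A$.
\end{quote}
Conditions (B1)--(B5) imply (R), by Proposition~\ref{prop:BR}. Throughout, we put
\[
\theta=\frac{m}{2m+1},\qquad\text{so that}\quad \tfrac13\le\theta<\tfrac12 .
\]

\begin{theorem}\label{thm:main}
Assume $(\star)$ and \textup{(R)}. Then
\[
N_{\Br}(B)\ll B^{m+1/2}.
\]
Moreover $N_{\Br}(B)\ll_\eps B^{m+\theta+\eps}$ for all $\eps>0$, unless some element of order $2$ in $A$ has non-zero residue along exactly one $Z_i$, and $\pi(Z_i)$ is a hyperplane.
\end{theorem}

The exponent $m+1/2$ cannot be lowered in general, even under Bright's hypotheses and for the classes that he considers.

\begin{theorem}\label{thm:sharp}
\textup{(1)} For every $k$ and $m$, there is a family satisfying $(\star)$ and \textup{(R)} for which $N_{\Br}(B)\gg B^{m+1/2}$.

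\textup{(2)} For $k=\QQ$ and $m=1$, there is a family satisfying $(\star)$ and \textup{(B1)--(B5)} in which a class from $\H^1(K,\Pic\Xg)$ obstructs the Hasse principle on $\gg B^{3/2}/\log B$ fibres of height at most $B$.
\end{theorem}

We do not assume, or prove, that $\Br X_P/\Br k$ is finite. The classes which do not come from $A$ are controlled by the next two results, which need no condition on the degenerate fibres.

\begin{theorem}\label{thm:large}
Assume $(\star)$. For each $\eps>0$ there is a constant $c$ such that, for every $P\in U(k)$ and every prime $\ell>cH(P)^\eps$, the $\ell$-primary part of $\Br X_P$ is orthogonal to the whole of $X_P(\Ad)$.
\end{theorem}

\begin{theorem}\label{thm:generic}
Assume $(\star)$. Then $X_P(\Ad)^{\Br}=X_P(\Ad)^{\spec_P(A)}$ for all but $O_\eps(B^{m+\theta+\eps})$ points $P\in U(k)$ of height at most $B$.
\end{theorem}

\begin{remark}
If (R) holds and $A\ne0$, our proof also shows that all but $O(B^{m+1/2})$ of the locally soluble fibres have a Brauer--Manin obstruction to weak approximation. In the setting $(\star)$, this gives a power saving in \cite[Theorem~1.6]{BBL}. We do not claim that the secondary exponent $\theta$ is optimal.
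\end{remark}

Cohomology of schemes is \'etale, and $\mmu=\QZ(1)$. For an Abelian group $G$, we write $G\{\ell\}$ for the $\ell$-primary part and $G^\vee$ for $\mathrm{Hom}(G,\QZ)$. The ring of integers of $k$ is $\fo$, and a finite place $v$ has residue field $\FF_v$ of order $q_v$. Finite sets of places $S$ contain the infinite places. Implied constants, and exponents called $C$, may depend on $k$ and the family; implied constants may also depend on $\eps$.

\section{Outline of the proof}\label{sec:outline}

Bright shows that generic classes take many values at a place where $P$ meets the discriminant transversely. Our starting point is that, for classes of order $\ell$, any intersection multiplicity prime to $\ell$ serves equally well (Sections~\ref{sec:res} and~\ref{sec:surj}). So an obstruction from $A$ forces some factor of the discriminant to take a value which is an $\ell$th power, apart from primes at which $P$ meets a fixed subset of codimension $2$. In Section~\ref{sec:sieve} we count such $P$, combining the ideas of Ekedahl's sieve \cite{Ekedahl} and Heath-Brown's square sieve \cite{HB}.

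Theorem~\ref{thm:large} is proved in Section~\ref{sec:const}, one place at a time. At places of good reduction, constancy of evaluation maps has been studied by Colliot-Th\'el\`ene and Skorobogatov \cite{CTSgood} and by Bright and Newton \cite{BN}. We must allow arbitrary reduction, including at places above $\ell$. At places of small norm we restrict to a curve and bound the component group of its Jacobian. At places of large norm, $P$ meets the discriminant with bounded multiplicity. We then import a semistable model from characteristic zero by an ultraproduct argument in the style of Ax and Kochen \cite{AK}, and study it using $p$-adic vanishing cycles and, as in \cite{SS}, vertical $1$-cycles.

For the primes $\ell\ll B^\eps$ we show in Section~\ref{sec:spec} that specialisation is almost always surjective on $\ell$-primary parts. For fixed $\ell$ this is an instance of Hilbert's irreducibility theorem; compare \cite{Harari,CC}. We need polynomial dependence on $\ell$. As in Zywina's work on Abelian varieties \cite{Zywina}, it comes from a sieve and the structure of the monodromy groups modulo $\ell$. Section~\ref{sec:proof} assembles the upper bounds, and Section~\ref{sec:ex} contains the examples.

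We make two reductions. If the fibres have dimension $d\le1$, they are points or conics and all their Brauer classes are constant. So we assume $d\ge2$. We also shrink $U$ to the complement of a hypersurface $\Delta=0$, where $\Delta$ is a form over $\fo$, vanishing on each $\pi(Z_i)$ if (R) is assumed. This discards $O(B^m)$ points. For Theorem~\ref{thm:large}, we cover the original $U$ by finitely many such sets.

\section{Residue maps}\label{sec:res}

Let $\Pi=\pi_1(U,\bar\eta)$ and $M=\H^2(\Xg,\mmu)$, and define
\[
A=\mathrm{coker}\bigl(\Pic X\otimes\QZ\to M^\Pi\bigr).
\]
The group $\Pic\Xg$ is free of finite rank, and $\H^1(\Xg,\mmu)=0$. The image of $\Pic X$ has finite index in the Galois invariants of $\Pic\Xg$. Hence the Kummer and Hochschild--Serre sequences embed $\H^1(K,\Pic\Xg)$ and $\Br X_\eta/\Br K$ in $A$.

For $P\in U(k)$, let $\Pi_P\subset\Pi$ be the image of $\Gal(\bar k/k)$, defined up to conjugacy. Since $\H^3(k,\mmu)=0$, we have
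\begin{equation}\label{eq:HS}
M^{\Pi_P}\cong\H^2(X_P,\mmu)/\Br k\twoheadrightarrow\Br X_P/\Br k .
\end{equation}
Restricting to $M^\Pi$ gives $\spec_P\colon A\to\Br X_P/\Br k$.

The maps $\rho_Z$ are a version of the relative residues of \cite{BBL}, which it is convenient to construct on the fibre square. The projection $\pr_1\colon X_U\times_UX_U\to X_U$ has the diagonal as a section, and $\R^1\pr_{1*}\mmu=0$. By the Leray spectral sequence, each $\alpha\in M^\Pi$ comes from a unique class
\[
\tilde\alpha\in\H^2(X_U\times_UX_U,\mmu)
\]
vanishing on the diagonal. Wherever $\alpha$ lifts to a class $\beta$ on the total space, uniqueness gives $\tilde\alpha=\pr_2^*\beta-\pr_1^*\beta$. So the Brauer class of $\tilde\alpha$ depends only on the image of $\alpha$ in $A$, and
\begin{equation}\label{eq:diff}
\tilde\alpha(y_0,y)=\spec_P(\alpha)(y)-\spec_P(\alpha)(y_0)\qquad\text{for }y_0,y\in X_P(k_v).
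\end{equation}
For a split divisor $Z$ with image $D$, let $Z^\circ$ be the dense open subset of the generic fibre of $Z\to D$ where $\pi$ is smooth. We define
\[
\rho_Z(\alpha)\in\H^1(Z^\circ\times_{k(D)}Z^\circ,\QZ)
\]
to be the residue of $\tilde\alpha$.

\begin{lemma}\label{lem:res}
The group $\rho_Z(A)$ is finite, and it injects into the cohomology of the geometric generic fibre of $\pr_1\colon Z^\circ\times Z^\circ\to Z^\circ$. In particular, \textup{(R)} implies that $A$ is finite.
\end{lemma}
\begin{proof}
By functoriality of residues, $\rho_Z(\alpha)$ vanishes on the diagonal. If it dies on the geometric generic fibre, then on the generic fibre it comes from the function field of $Z^\circ$, and restricting to the diagonal shows that it is zero. Thus $\rho_Z(A)$ injects into $\H^1(Z^\circ\times Z^\circ,\QZ)/\H^1(k(D),\QZ)$. This quotient is finite for any smooth, geometrically connected variety over a finitely generated field of characteristic zero \cite[Theorem~1]{KL}.
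\end{proof}

The following is a purity statement in the spirit of \cite[Section~5]{BBL}.

\begin{proposition}\label{prop:BR}
Conditions $(\star)$ and \textup{(B1)--(B5)} imply \textup{(R)}.
\end{proposition}
\begin{proof}
Take for the $Z_i$ the divisors above the components of $\Delta=0$, and let $\alpha\in M^\Pi$ have all residues zero. Work over $\bar k$. Let $X^\circ\subset\bar X$ be the smooth locus of $\pi$, and let $f\colon X^\circ\to W$ be the map onto its image. By (B1)--(B3), the complements of $X^\circ$ and $W$ have codimension at least $2$ and $3$ respectively. By purity, $\tilde\alpha$ extends to $X^\circ\times_WX^\circ$.

Let $W'$ be a strict Henselisation of $W$. Then $X'=X^\circ\times_WW'$ is regular and integral, and has a section $s$. We claim that $\H^i(X',\mmu)$ injects into $\H^i(\Xg,\mmu)$ for $i=1,2$. On the generic fibre, a class in the kernel comes from the function field of $W'$; pulling back by $s$ shows that it vanishes there. This settles $i=1$. For $i=2$, the class is then a combination of classes of vertical prime divisors, and these are principal by (B1) and (B2).

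So $\R^1f_*\mmu=0$, and sections of $\R^2f_*\mmu$ are determined generically. The local classes $(s\circ f,\mathrm{id})^*\tilde\alpha$ therefore glue, and $\alpha$ lies in the subgroup $\H^0(W,\R^2f_*\mmu)$ of $M$. Consider the exact sequence
\[
\H^2(W,\mmu)\to\H^2(X^\circ,\mmu)\to\H^0(W,\R^2f_*\mmu)\to\H^3(W,\mmu).
\]
By purity and (B4), the first two terms are $\Pic\PP^m_{\bar k}\otimes\QZ$ and $\Pic\bar X\otimes\QZ$, and the last is zero. So the third is $N\otimes\QZ$, where $N=\Pic\bar X/\Pic\PP^m_{\bar k}$. The group $N$ embeds in $\Pic\Xg$, so is torsion-free, and $\H^1(k,N)=0$ by (B5). As $\alpha$ is Galois invariant, it comes from $\H^0(k,N)\otimes\QZ$. Since $\Pic X\to\H^0(k,N)$ has finite cokernel, $\alpha$ vanishes in $A$.
\end{proof}

\section{Surjectivity of evaluation maps}\label{sec:surj}

Assume (R). Let $F_i$ be a form over $\fo$, irreducible over $k$, defining $\pi(Z_i)$. Put $C_i=\rho_{Z_i}(A)$, and view $C_i^\vee$ as a subgroup of $A^\vee$. The next result extends the main proposition of \cite[Section~4]{Bright} to non-transverse intersections.

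\begin{proposition}\label{prop:surj}
There are a finite set of places $S$ and non-constant forms $G_i$ over $\fo$, with $G_i$ coprime to $F_i$ over $k$, having the following property. Let $P\in U(k)$ have coordinates $x\in\fo^{m+1}$, and put
\[
e_i(x)=\gcd\{v(F_i(x)): v\notin S,\ v(G_i(x))=0\}.
\]
If $X_P(\Ad)\neq\emptyset$, then the image of the Brauer--Manin map $X_P(\Ad)\to A^\vee$ contains a coset of $\sum_ie_i(x)C_i^\vee$.
\end{proposition}

\begin{corollary}\label{cor:surj}
If $X_P(\Ad)$ is non-empty and does not surject onto $A^\vee$, then there is $\alpha\in A$ of prime order $\ell$ such that $\ell\mid e_i(x)$ whenever $\rho_{Z_i}(\alpha)\ne0$.
\end{corollary}
\begin{proof}
Take $\alpha$ of prime order annihilating the proper subgroup $\sum e_i(x)C_i^\vee$. Then $e_i(x)\rho_{Z_i}(\alpha)=0$ for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surj}]
Fix $i$ and drop it from the notation. Choose $G$ divisible by all irreducible factors of $\Delta$ other than $F$. Put $\sW=\{G\ne0\}\subset\PP^m_{\fo_S}$ and $\sD=\{F=0\}\subset\sW$. After enlarging $S$ and multiplying $G$ by a form coprime to $F$, we may assume the following. The scheme $\sD$ is smooth, and $\#A$ is invertible in $\fo_S$. An open subset of $X$ extends to a smooth $\sW$-scheme $\sX$, in which the inverse image $\sZ$ of $\sD$ is a model of a dense open subset of $Z$. Finally, the Brauer classes $\tilde\alpha$ extend to the complement of $\sZ\times_\sD\sZ$ in $\sX\times_\sW\sX$.

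Their residues define a homomorphism $\pi_1(\sZ\times_\sD\sZ)\to C^\vee$, that is, a $C^\vee$-torsor. By Lemma~\ref{lem:res}, this torsor has geometrically integral fibres over a dense open subset $\sZ'$ of the first factor. Apply the Lang--Weil estimate to the fibres of $\sZ'\to\sD$, and to the twists of the fibres of the torsor. After a further change of $S$ and $G$, we find that above each point of $\sD(\FF_v)$ there is a point $z_0\in\sZ'(\FF_v)$, and that every element of $C^\vee$ is the Frobenius at some $\FF_v$-point $(z_0,z)$.

Now suppose that $v\notin S$, $v(G(x))=0$ and $e=v(F(x))>0$. Take $z_0,z$ above the reduction of $P$, and lift them to $y_0,y\in X_P(k_v)$ by Hensel's lemma. The $\fo_v$-point $(y_0,y)$ meets $\sZ\times_\sD\sZ$ with multiplicity $e$. By functoriality of residues \cite[Section~3.7]{CTS}, the character $\alpha\mapsto\inv_v\tilde\alpha(y_0,y)$ is, up to a fixed sign, $e$ times the Frobenius at $(z_0,z)$. By \eqref{eq:diff}, varying the local point at $v$ moves the image in $A^\vee$ through a whole coset of $eC^\vee$.

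Since $F_j$ divides $G_i$ for $j\ne i$, each place arises in this way for at most one $i$. Summing over the places gives the result.
\end{proof}

\section{Constancy of evaluation maps}\label{sec:const}

In this section we assume only $(\star)$. For $v$ finite and $P\in U(k_v)$ with primitive integral coordinates $x$, put $\lambda_v(P)=v(\Delta(x))$. Fix a projective embedding of $X$, with hyperplane class $h$. Let $z=h^d\in\CH_0(X_P)$; its degree $N_0$ is independent of $P$. Recall that $\Br X_P$ pairs with $\CH_0(X_P)$.

\begin{proposition}\label{prop:small}
There is $C$ such that, for all finite $v$, all $P\in U(k_v)$, all $y\in X_P(k_v)$ and all primes $\ell>(q_v(1+\lambda_v(P)))^C$, the group $\Br X_P\{\ell\}$ is orthogonal to $N_0y-z$.
\end{proposition}

\begin{proposition}\label{prop:bounded}
For each $N$ there is $c(N)$ with the following property. If $v$ has residue characteristic $p>c(N)$ and $P\in U(k_v)$ satisfies $\lambda_v(P)\le N$, then for every prime $\ell>c(N)$, including $\ell=p$, the group $\Br X_P\{\ell\}$ is orthogonal to all zero-cycles of degree zero.
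\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $P\in U(k)$ and $\cA\in\Br X_P\{\ell\}$, with $\ell>cH(P)^\eps$ and $c$ large. The product formula gives $q_v^{\lambda_v(P)}\ll H(P)^{\deg\Delta}$. So there is $N=N(\eps)$ such that $\lambda_v(P)\le N$ whenever $q_v\ge H(P)^{\eps/2C}$. Proposition~\ref{prop:bounded} therefore applies at all finite places except some with $q_v\ll H(P)^{\eps/2C}$. At those, Proposition~\ref{prop:small} applies, because $\lambda_v(P)\ll\log 2H(P)$. Infinite places contribute nothing, as $\ell$ is odd. Hence, for any adelic point,
\[
N_0\sum_v\inv_v\cA(y_v)=\sum_v\inv_v\cA(z)=0,
\]
and $\ell$ does not divide $N_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Fix a large integer $a$. By Bertini's theorem, any point of $X_U$ lies on a smooth, geometrically connected curve cut out in its fibre by $d-1$ forms of degree $a$. These curves have a fixed genus $g\ge2$. Spreading out, we get a finite open cover $X_U=\bigcup W_j$ and, over each $W_j$, a smooth family of such curves $C_{j,y}\ni y$.

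For a closed subscheme $\sY$ of a projective $\fo$-scheme and a $k_v$-point $y$ of the latter, let $v(y,\sY)$ be the valuation of the pull-back to $\fo_v$ of the ideal of $\sY$. If $\sY_k\subset\sY'_k$ as sets, the Nullstellensatz gives
\[
v(y,\sY)\ll1+v(y,\sY'),
\]
uniformly in $v$ and $y$. We use this twice. Take a projective model $\sX\to\PP^m_\fo$ of $\pi$, and let $\sY_j$ be the closure of $X\setminus W_j$. Comparing $\bigcap\sY_j$ with $\Delta=0$, we find $j$ with $v(y,\sY_j)\ll1+\lambda_v(P)$; in particular $y\in W_j$. Next let $\overline M_g$ be the coarse moduli scheme of stable curves over $\fo$, with reduced boundary $\partial$. Working on the closure of the graph of $W_j\to\overline M_g$, we obtain $v([C_{j,y}],\partial)\ll1+\lambda_v(P)$.

The curve $C_{j,y}$ has semistable reduction over an extension $L/k_v$ of bounded degree. Let $\nu$ be the number of nodes on the special fibre of its minimal regular model over $L$. This is the intersection number with the boundary of the moduli stack, so
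\[
\nu\le[L:k_v]\,v([C_{j,y}],\partial)\ll1+\lambda_v(P).
\]
Let $J$ be the Jacobian. The order of its component group is the number of spanning trees of the dual graph. This graph has $\nu$ edges and first Betti number at most $g$, so has at most $(1+\nu)^g$ spanning trees. Thus $J(L)$ has a pro-$p$ subgroup of index at most $(1+\nu)^g(1+\sqrt{q_L})^{2g}$, where $p$ and $q_L$ are the characteristic and order of the residue field.

If $C$ is large, $J(L)$ is therefore $\ell$-divisible. So $\Br X_P\{\ell\}$ kills the push-forward of the degree-zero class $a^{d-1}N_0y-h$ on the curve over $L$. This push-forward is $[L:k_v]a^{d-1}(N_0y-z)$, and the multiplier is prime to $\ell$.
\end{proof}

We prepare for Proposition~\ref{prop:bounded} with three lemmas. Let $R$ be a complete discrete valuation ring with uniformiser $\varpi$ and perfect residue field. Let $\sX$ be a projective $R$-scheme whose generic fibre is geometrically connected of dimension $d\ge2$. Assume that $\sX$ is \emph{strictly semistable}: it is covered by open sets \'etale over schemes
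\begin{equation}\label{eq:chart}
\Spec R[x_0,\dots,x_d]/(x_0\cdots x_r-\varpi).
\end{equation}
Let $j$ be the inclusion of the generic fibre. Let $Y=\bigcup Y_a$ be the special fibre, $h$ its hyperplane class, and $\omega^1$ the locally free sheaf of relative logarithmic differentials on $Y$. Assume that the strata (the components of intersections of the $Y_a$) have rational points; this holds after an unramified extension.

Let $\Sigma$ be the dual complex, with coboundary $\delta$. Write $Y_\sigma$ for the stratum of a simplex $\sigma$, and $\sigma\colon a\to b$ for an oriented edge. A $1$-cochain $c$ gives a divisor $D_a(c)=\sum_{\sigma\colon a\to b}c(\sigma)Y_\sigma$ on each $Y_a$, the sum being over edges leaving $a$. Define also
\[
\Theta\colon\prod_a\Pic^0Y_a\to\prod_a\Alb Y_a,\qquad
(L_a)\mapsto\Bigl(\sum_{\sigma\colon a\to b}(L_b-L_a)|_{Y_\sigma}\cdot h^{d-2}\Bigr)_a .
\]
We call $Y$ \emph{$\ell$-good} if the following hold.
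\begin{enumerate}
\item[(a)] $\H^1(Y,\OO_Y)=\H^0(Y,\omega^1)=0$.
\item[(b)] A $\QZl$-valued $1$-cochain $c$ with $D_a(c)=0$ in $\Pic\bar Y_a\otimes\QZl$ for all $a$ is zero.
\item[(c)] A $\QZl$-valued $0$-cochain $u$ with $\deg D_a(\delta u)=0$ for all $a$ is constant.
\item[(d)] Each $\Pic^\tau Y_a$ is smooth with component group of order prime to $\ell$, and $\Theta$ is an isogeny of degree prime to $\ell$.
\end{enumerate}

\begin{lemma}\label{lem:zero}
Suppose that the residue field $\kappa$ of $R$ has characteristic zero, and that the generic fibre has first Betti number zero. Then there are $\ell_0$ and a model of $(Y,h,\omega^1)$ over a finitely generated subring $\kappa_0\subset\kappa$, all of whose fibres are $\ell$-good for all $\ell>\ell_0$.
\end{lemma}
\begin{proof}
We may view $Y$ as a complex variety. As $Y$ is reduced, specialisation of geometric fundamental groups is surjective, so $\H^1(Y,\QQ)=0$. The Mayer--Vietoris spectral sequence degenerates at $E_2$ for weight reasons. Hence $\H^1(\Sigma,\QQ)=0$, and the difference of restrictions
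\begin{equation}\label{eq:inj}
\bigoplus_a\H^1(Y_a,\mathbb C)\to\bigoplus_{\text{edges }\sigma}\H^1(Y_\sigma,\mathbb C)
\end{equation}
is injective. It is then injective on each Hodge summand, and Mayer--Vietoris for $\OO_Y$ gives $\H^1(Y,\OO_Y)=0$.

Let $J_\sigma$ be the Jacobian of a smooth linear curve section of $Y_\sigma$. By \eqref{eq:inj} and the Lefschetz theorem, the difference map $\prod\Pic^0Y_a\to\prod J_\sigma$ has finite kernel. Up to sign, $\Theta$ is the pull-back of the principal polarisation along this map, so it is an isogeny.

Next let $c$ be a real $1$-cochain such that every $D_a(c)$ is numerically trivial. We claim that $c=0$. For $\sigma\colon a\to b$, the normal bundles of $Y_\sigma$ in $Y_a$ and $Y_b$ add up to $-\sum_\tau Y_\tau$, where $\tau$ runs over the triangles containing $\sigma$. Orient these compatibly with $\sigma$. Then
\[
(D_a(c)-D_b(c))|_{Y_\sigma}=-\sum_\tau(\delta c)(\tau)Y_\tau .
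\]
Take degrees, multiply by $c(\sigma)$ and sum over the edges. This gives $\sum_\tau(\delta c)(\tau)^2\deg Y_\tau=0$. So $\delta c=0$, and $c=\delta u$ for some $u$. The claim now follows from the identity
\begin{equation}\label{eq:lap}
\sum_\sigma(\delta u)(\sigma)^2\deg Y_\sigma=-\sum_au(a)\deg D_a(\delta u).
\end{equation}

A section of $\omega^1$ restricts on each $Y_a$ to a $1$-form with logarithmic poles along the $Y_\sigma$. Its residues are constants, opposite on the two sides of $Y_\sigma$, and so form a complex $1$-cochain $c$. By the residue theorem each $D_a(c)$ is cohomologically trivial, so $c=0$ by the claim. The forms are therefore regular and agree on the $Y_\sigma$, and they vanish by \eqref{eq:inj}. This proves (a) for $Y$.

Now spread out. Property (a), the Picard schemes and the isogeny $\Theta$ extend over a suitable $\kappa_0$. By the claim, the intersection numbers of the $D_a(c)$ with finitely many curves define an injective integer matrix on $1$-cochains. We spread out these curves as well, and obtain (b) for all $\ell$ not dividing a fixed non-zero maximal minor. Similarly, \eqref{eq:lap} and connectedness of $\Sigma$ give (c) for large $\ell$.
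\end{proof}

In the next two lemmas, $R$ is the ring of integers of a finite extension $L/\QQ_p$ with ramification index $e<p-1$, and $p\ge5$.

\begin{lemma}\label{lem:wild}
If \textup{(a)} holds, then $\H^0(\sX,\R^2j_*\mmu_p)=0$.
\end{lemma}
\begin{proof}
After an unramified extension, we may suppose that $L'=L(\zeta_p)$ is totally ramified over $L$, of degree $a\mid p-1$. Choose a uniformiser $t$ of $L'$ with $t^a\in L$. The group $G=\Gal(L'/L)$ acts on $t$ by a character $\psi$ of order $a$. The valuation of $\zeta_p-1$ is $b=ae/(p-1)$, so $G$ acts on $\mmu_p$ by $\psi^b$. Note that $0<b<a$.

The base change of $\sX$ to $\fo_{L'}$ still has special fibre $Y$. Let $j'$ be the inclusion of its generic fibre, and let $\sM$ be the restriction to $Y$ of $\R^2j'_*\mmu_p^{\otimes2}$. Since $p\nmid a$, the sheaf $\R^2j_*\mmu_p$ is the $\psi^b$-eigensheaf of $\sM$.

We use the theorem of Bloch, Kato and Hyodo \cite{BK,Hyodo}, in its form for base changes of semistable schemes (see \cite[Theorem~3.3.7]{Sato} and \cite{Tsuji}). It states the following. The sheaf $\fU^0=\sM$ is generated by symbols $\{g,g'\}$, with $g,g'$ local sections of $j'_*\Gm$. For $s\ge1$, let $\fU^s$ be generated by the symbols $\{1+t^sf,g\}$ with $f$ regular, and let $\fV^s$ be generated by $\fU^{s+1}$ and the symbols $\{1+t^sf,t\}$. Then $\fU^s=0$ for $s\ge pb$. For $0<s<pb$, sending these symbols to $f\dlog g$ and to $f$ respectively gives isomorphisms
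\begin{equation}\label{eq:BKH}
\fU^s/\fV^s\cong\begin{cases}\omega^1/\dd\OO_Y&(p\nmid s),\\ \omega^1/\ker\dd&(p\mid s),\end{cases}
\qquad \fV^s/\fU^{s+1}\cong\OO_Y/\ker\dd .
\end{equation}

For $\gamma\in G$, the ratio $\gamma g/g$ is congruent modulo $t$ to an $a$th root of unity. So $G$ acts trivially on $\fU^0/\fU^1$, and by $\psi^s$ on the pieces \eqref{eq:BKH}. If $s=ps'$ with $0\le s'<b$, then $\psi^s=\psi^{s'}\ne\psi^b$. It thus suffices to show that $\mathrm{gr}^s=\fU^s/\fU^{s+1}$ has no non-zero global section when $0<s<pb$ and $p\nmid s$.

Let $\tilde\omega^1$ be the sheaf of absolute logarithmic differentials on $Y$, which is an extension
\[
0\to\OO_Y\dlog t\to\tilde\omega^1\to\omega^1\to0 .
\]
Put $\nabla f=\dd f+sf\dlog t$. At the generic points of $Y$ the extension splits by means of ordinary differentials, so $\nabla\colon\OO_Y\to\tilde\omega^1$ is injective. We claim that $\mathrm{gr}^s\cong\tilde\omega^1/\nabla\OO_Y$.

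The sheaf $\OO_Y/\ker\dd$ embeds in $\omega^1$. By the Cartier isomorphism, $\omega^1/\dd\OO_Y$ is an extension of a subsheaf of $\omega^2$ by a sheaf isomorphic to $\omega^1$. Hence sections of $\mathrm{gr}^s$ are determined at generic points. There, the rule $f\dlog g\mapsto\{1+t^sf,g\}$ is a well-defined homomorphism \cite[Section~4]{BK}. As $\tilde\omega^1$ is locally generated by such forms, the rule defines a surjection $\phi\colon\tilde\omega^1\to\mathrm{gr}^s$. For a unit $f$, the Steinberg relation gives $\phi(\nabla f)=\{1+t^sf,t^sf\}=0$. Every function is locally a sum of units, so $\phi\circ\nabla=0$. Conversely, by \eqref{eq:BKH}, a section of $\ker\phi$ is locally congruent modulo $\nabla\OO_Y$ to some $f\dlog t$ with $\dd f=0$, and this equals $\nabla(f/s)$. The claim follows.

Finally, (a) gives $\H^0(Y,\tilde\omega^1)=\H^0(Y,\OO_Y)\dlog t=\nabla\H^0(Y,\OO_Y)$. So $\H^0(Y,\mathrm{gr}^s)$ injects into $\H^1(Y,\OO_Y)=0$.
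\end{proof}

\begin{lemma}\label{lem:const}
If $Y$ is $\ell$-good, then every $\cA\in\Br\sX_L\{\ell\}$ is orthogonal to all zero-cycles of degree zero.
\end{lemma}
\begin{proof}
As $\sX$ is regular, $\R^1j_*\Gm=0$. So there is an exact sequence
\[
0\to\H^2(\sX,j_*\Gm)\to\Br\sX_L\to\H^0(\sX,\R^2j_*\Gm),
\]
and the $n$-torsion of $\R^2j_*\Gm$ is $\R^2j_*\mmu_n$. We first show that $\cA$ dies in the last group. For $\ell=p$ this follows from Lemma~\ref{lem:wild}.

For $\ell\ne p$, purity shows that $\cA$ is \'etale locally a combination of the cup products $x_a\cup x_b$ of local equations of distinct components. The coefficients are the iterated residues of $\cA$, first along $Y_a$ and then along $Y_\sigma$. After trivialising the Tate twist over the algebraic closure of the residue field, they form a $\QZl$-valued $1$-cochain $c$. Now $D_a(c)$ is the divisor of residues of a class in $\H^1$ of an open subset of $\bar Y_a$. By the Gysin sequence it vanishes in $\H^2(\bar Y_a,\QZl(1))$, which contains $\Pic\bar Y_a\otimes\QZl$. So $c=0$ by (b).

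Thus $\cA\in\H^2(\sX,j_*\Gm)$. The valuation map $j_*\Gm\to\bigoplus_a\ZZ_{Y_a}$ sends it to classes $\chi_a\in\H^2(Y_a,\ZZ)\{\ell\}=\H^1(Y_a,\QZl)$. Evaluating at Frobenius elements, we view $\chi_a$ as a character of $\CH_0(Y_a)$. For a $1$-cycle $E$ on $\sX$, put
\[
\chi(E)=\sum_a\chi_a(Y_a\cdot E).
\]
This depends only on the rational equivalence class of $E$. If $E$ is the closure of a closed point $y$ of $\sX_L$, then pulling back to the normalisation of $E$ gives
\begin{equation}\label{eq:eval}
\inv\cA(y)=\chi(E).
\end{equation}

We claim that $\chi(E)=0$ for every integral curve $E\subset Y$. Choose regular parameters $x_1,\dots,x_d$ of $\sX$ at the generic point of $E$, such that $\varpi$ is a product of some of them. The equations $x_1=\dots=x_d$ define an integral surface in $\sX$, flat over $R$ and regular at that point. Take a rational function on the surface which is a uniformiser along $E$ and a unit at the other generic points of its special fibre. Its divisor is $E+E'$, where $E'$ is horizontal and $E'_L$ is rationally equivalent to zero. So $\chi(E)=-\chi(E')=0$ by \eqref{eq:eval}.

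Apply this to $E=\sum_aL_a\cdot h^{d-2}$, where $L_a$ is an algebraically trivial line bundle on $Y_a$. Since $\sum Y_a$ is principal, the cycles $Y_a\cdot E$ are those defining $\Theta((L_a))$. Let $\FF$ be the residue field. By the first part of (d), the geometric part of $\pi_1^{\mathrm{ab}}(Y_a)$ has the same $\ell$-primary part as $(\Alb Y_a)(\FF)$ \cite[Proposition~9]{KS}. So on cycles of degree zero, $\chi_a$ factors through the Albanese map. By the second part of (d), $\Theta$ is surjective on $\ell$-primary parts of $\FF$-points. Hence $\chi_a$ kills cycles of degree zero, that is, $\chi_a=u(a)\deg$ for some $u(a)\in\QZl$.

Now take $E=Y_a\cdot h^{d-1}$. This gives $\deg D_a(\delta u)=0$, so $u$ is constant by (c). Then \eqref{eq:eval} reads $\inv\cA(y)=u\deg y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Suppose that there are counterexamples $(v_i,P_i,\ell_i)$ with $p_i,\ell_i\to\infty$. They remain counterexamples over extensions $L_i/k_{v_i}$ of bounded degree, once $i$ is large; to begin with, take $L_i=k_{v_i}$. Fix a non-principal ultrafilter on the indices, to which ``almost all'' will refer.

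Let $R$ be the ultraproduct of the rings $\fo_{L_i}$. It is a valuation ring containing $k$, whose maximal ideal is generated by a sequence of uniformisers $\varpi=(\varpi_i)$. Put $\fq=\bigcap_n\varpi^nR$. Then $\bar R=R/\fq$ is a complete discrete valuation ring, whose residue field $\kappa$ is the ultraproduct of the residue fields and has characteristic zero. The ring $R[1/\varpi]=R_\fq$ is local, with residue field $\bar R[1/\varpi]$. Since $\lambda_{v_i}(P_i)\le N$, the $P_i$ define a point $P\in U(R_\fq)$. Let $\bar P\in U(\bar R[1/\varpi])$ be its reduction.

We apply semistable reduction in residue characteristic zero \cite{KKMS} to $X_{\bar P}$. After adjoining a root of $\varpi$ and making an unramified extension, it gives a strictly semistable model $\bar\sX$, whose strata have rational points. This model is obtained from the closure of $X_{\bar P}$ in the given projective space by blowing up an ideal trivial on the generic fibre. The extension of $\bar R$ is induced by extensions of the $L_i$ of bounded degree, so we may assume that it is trivial. Thus $\bar\sX$ is the closure of $X_{\bar P}$ under an embedding given by finitely many forms of equal degree.

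Lift these forms to $R$. By properness and Nakayama's lemma, the lifts embed the $R_\fq$-scheme $X_P$ in a projective space. Let $\sX$ be its schematic closure over $R$. This is flat and of finite type over a valuation ring, hence of finite presentation. Its base change to $\bar R$ is flat with generic fibre $X_{\bar P}$, and so equals $\bar\sX$.

Next lift the coordinates of the charts \eqref{eq:chart} of $\bar\sX$. As $\fq\subset\varpi^2R$, the lifts satisfy $x_0\cdots x_r=\varpi(1+\varpi y)$. Near the closed fibre we can absorb $1+\varpi y$ into $x_0$, and the resulting map to \eqref{eq:chart} is \'etale by the fibrewise criterion. By properness, finitely many such charts cover $\sX$.

The scheme $\sX$, its charts and the identification of $\sX[1/\varpi]$ with $X_P$ are all defined over a finitely generated subring $R_0\subset R$. The inclusion of $R_0$ is induced by homomorphisms $R_0\to\fo_{L_i}$, defined for almost all $i$. Base change along these gives strictly semistable models of $X_{P_i}$ over $\fo_{L_i}$. In the same way, for almost all $i$, their special fibres are fibres of the model over $\kappa_0$ that Lemma~\ref{lem:zero} attaches to $\bar\sX$, and so are $\ell_i$-good. The ramification indices of the $L_i$ are bounded, so Lemma~\ref{lem:const} gives a contradiction.
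\end{proof}

\section{Sieve estimates}\label{sec:sieve}

Put $n=m+1$. Let $\fo(B)$ be the set of elements of $\fo$ all of whose conjugates have absolute value at most $B^{1/[k:\QQ]}$. A residue class modulo an ideal $\fr$ contains $O(B/\N\fr+1)$ of them, and the same holds for cosets of fractional ideals in such a box. There is a constant $c$ such that every point of height at most $B$ has coordinates in $\fo(cB)^n$ \cite[Section~13.4]{Serre}.

For a function $f$ on $\FF_q^n$, write $\hat f(\xi)=q^{-n}\sum_xf(x)\psi(\xi\cdot x)$, with $\psi$ a non-trivial additive character. Call a collection of such functions \emph{admissible} if, uniformly,
\[
f=O(1),\qquad\hat f(0)=0,\qquad\hat f=O(1/q).
\]
If $f$ is bounded, has mean zero and is invariant under scaling by $\FF_q^\times$, then it is admissible. Indeed, averaging over scalars replaces $\psi(\xi\cdot x)$ by $1$ on the hyperplane $\xi\cdot x=0$, and by $-1/(q-1)$ elsewhere.

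\begin{lemma}\label{lem:sieve}
Let $\fr\subset\fo$ be an ideal with $T=B/\N\fr\ge1$, and put $Q=T^{1-\theta}$. Let $\sP$ be a non-empty set of primes of norm at most $Q$, not dividing $\fr$. Let $f_\fp$, for $\fp\in\sP$, be admissible functions on $\FF_\fp^n$. Suppose that $E\subset\fo(B)^n$ lies in one class modulo $\fr$, and that $|\sum_\fp f_\fp(x)|\ge\gamma\#\sP$ on $E$, where $\gamma>0$. Then $\#E\ll\gamma^{-2}T^n/\#\sP$.
\end{lemma}
\begin{proof}
Choose a non-negative Schwartz function on $(k\otimes\mathbb R)^n$, at least $1$ on the unit box, whose Fourier transform has compact support. Let $w$ be its dilation by $B^{1/[k:\QQ]}$. We expand $\sum_xw(x)|\sum_\fp f_\fp(x)|^2$, with $x$ running over the given class. The diagonal terms contribute $O(T^n\#\sP)$.

For $\fp\ne\fq$, apply Poisson summation modulo $\fr\fp\fq$. The zero frequency vanishes. The support of $\hat w$ contains a non-zero frequency only if $\N(\fp\fq)\gg T$, and then it contains $O((\N(\fp\fq)/T)^n)$ of them. By the Chinese remainder theorem, each contributes $O(T^n/\N(\fp\fq))$. So the pair contributes $O(Q^{2n-2})$. Since $1-\theta=n/(2n-1)$, we have $Q^{2n-2}=T^n/Q\ll T^n/\#\sP$. Altogether $\gamma^2(\#\sP)^2\#E\ll T^n\#\sP$.
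\end{proof}

\begin{proposition}\label{prop:power}
Fix a prime $\ell$, a finite set of places $S$, and non-constant forms $F,G$ over $\fo$, with $F$ irreducible and coprime to $G$ over $k$. Let $E(F,G)$ be the set of $x\in\fo(B)^n$ such that $F(x)\ne0$, and $\ell\mid v(F(x))$ for all $v\notin S$ with $v(G(x))=0$.
\begin{enumerate}
\item If $F$ is linear, then $\#E(F,G)\ll B^{m+1/\ell}$.
\item If $F,F'$ are non-proportional linear forms and $\ell=2$, then we have $\#(E(F,G)\cap E(F',G'))\ll B^{m+1/3+\eps}$.
\item If $\deg F\ge2$, then $\#E(F,G)\ll B^{m+\theta+\eps}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may enlarge $S$, and make an integral linear substitution at the cost of multiplying $B$ by a constant. So we may assume that $\fo_S$ is principal, that the coefficient of $x_0^{\deg F}$ in $F$ is an $S$-unit, and that $F$ is square-free modulo every prime outside $S$. In the linear case we take $F=x_0$. Replacing $G$ by the resultant of $F$ and $G$ in $x_0$ can only enlarge the set. So we may also assume that $G$ involves only $x_1,\dots,x_m$, and is non-zero modulo every prime outside $S$.

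For $x\in E(F,G)$, let $\fr$ be the product of the primes $v\notin S$ with $\ell\nmid v(F(x))$. It divides both $F(x)$ and $G(x)$. Given $\fr$, there are $O(\N\fr^\eps)$ possible classes of $F(x)$ in $k^\times/k^{\times\ell}$. Each is represented by an element $c$ which is a unit away from $S$ and $\fr$.

(1) Here $\N\fr\le B$. We have $(x_0)=\mathfrak c\mathfrak b^\ell$, where the $\ell$th-power-free ideal $\mathfrak c$ is determined by $c$ and is divisible by $\fr$. By the unit theorem, an ideal of norm $N\le B$ has $O((B/N)^{1/2\ell})$ generators in $\fo(B)$. Summing over $\mathfrak b$, we get $O((B/\N\fr)^{1/\ell})$ values of $x_0$ for each $c$. There are $O(B^m\N\fr^{-1+\eps})$ choices of $x_1,\dots,x_m$ with $\fr\mid G(x)$. So each $\fr$ contributes
\begin{equation}\label{eq:r}
O(B^{m+1/\ell}\N\fr^{-1-1/\ell+\eps}),
\end{equation}
and the sum over $\fr$ converges.

(2) Let $\fr,\fr'$ be the ideals attached to the two forms. By \eqref{eq:r}, the $x$ for which either has norm greater than $B^{1/3}$ number $O(B^{m+1/3+\eps})$. For the remaining $x$, each of $F(x)$ and $F'(x)$ takes at most $\sum_{\N\fr\le B^{1/3}}O(B^{1/2}\N\fr^{-1/2+\eps})=O(B^{2/3+\eps})$ values. This gives $O(B^{m-1+4/3+\eps})$ points.

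(3) Suppose first that $\N\fr>B^{2/3}$. We discard the $O(B^m)$ points with $G(x)=0$, and fix $x_1,\dots,x_m$. There are $O(B^\eps)$ divisors $\fr$ of $G(x)$, and for each of them $x_0$ lies in $O(B^\eps)$ classes modulo $\fr$. The total is $O(B^{m+1/3+\eps})$.

Now fix $\fr$ of norm at most $B^{2/3}$. Fix also $c$, and one of the $O(\N\fr^{m-1+\eps})$ classes modulo $\fr$ on which $F$ and $G$ vanish. With $T,Q$ as in Lemma~\ref{lem:sieve}, let $\sP$ consist of the primes away from $S$ and $\fr$ whose norm $q\le Q$ is $1$ modulo $\ell$. Then $\#\sP\gg Q/\log Q$ for large $B$. Let $\chi_\fp$ be a multiplicative character of order $\ell$, and let $f_\fp$ be $\chi_\fp(F(x)/c)$ minus its mean.

Weil's bound says that the mean of $\chi_\fp(g)$ over an affine space is $O(q^{-1/2})$ when $g$ is non-constant, square-free and of bounded degree. We deduce that the $f_\fp$ are admissible. If $\ell\mid\deg F$, this follows from scale invariance. Otherwise, summing along lines through the origin shows that the mean of $\chi_\fp(F)$ is zero, and that for $\xi\ne0$
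\[
\Bigl|\sum_x\chi_\fp(F(x))\psi(\xi\cdot x)\Bigr|=q^{1/2}\Bigl|\sum_{\xi\cdot x=1}\chi_\fp(F(x))\Bigr|\ll q^{n-1}.
\]
Here the restriction of $F$ to $\xi\cdot x=1$ is square-free, and it is non-constant because $F$ is square-free of degree at least $2$.

If $F(x)\in ck^{\times\ell}$, then $\chi_\fp(F(x)/c)=1$ unless $\fp\mid F(x)$. Thus $\sum_\fp f_\fp(x)=\#\sP+O(Q^{1/2}+\log B)$. Lemma~\ref{lem:sieve} bounds the number of such $x$ in our class by $O(T^{m+\theta}\log B)$. The total is
\[
\ll\sum_\fr\N\fr^{m-1+\eps}(B/\N\fr)^{m+\theta}\log B\ll B^{m+\theta}\log B.\qedhere
\]
\end{proof}

\section{Surjectivity of specialisation}\label{sec:spec}

Here we assume only $(\star)$. Call $P\in U(k)$ \emph{$\ell$-exceptional} if $M\{\ell\}^{\Pi_P}\ne M\{\ell\}^\Pi$. For any other $P$, the group $\spec_P(A)$ contains $(\Br X_P/\Br k)\{\ell\}$, by \eqref{eq:HS}.

\begin{proposition}\label{prop:spec}
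There is $C$ such that, uniformly in the prime $\ell$ and in $B\ge2$, the number of $\ell$-exceptional points of height at most $B$ is $O(\ell^CB^{m+\theta}\log B)$.
\end{proposition}

Embed $\bar k$ in $\mathbb C$. Let $\Lambda$ be the Betti cohomology $\H^2(-,\ZZ(1))$ of a smooth complex fibre, and let $\Gamma\subset\mathrm{GL}(\Lambda)$ be the monodromy group. By Deligne \cite[4.2.6, 4.2.9]{Deligne}, $\Lambda\otimes\QQ$ is a semisimple $\Gamma$-module, and the Zariski closure $\mathbf G$ of $\Gamma$ has semisimple identity component $\mathbf G^0$. For large $\ell$ we have $M\{\ell\}=\Lambda\otimes\QZl$. The geometric fundamental group $\bar\Pi\subset\Pi$ then acts on $M[\ell]$ through the reduction $\Gamma_\ell$ of $\Gamma$.

\begin{lemma}\label{lem:mono}
For large $\ell$, the following hold.
\begin{enumerate}
\item If $P$ is $\ell$-exceptional, then $M[\ell]^{\Pi_P}\ne M[\ell]^\Pi$.
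\item The order of $\mathrm{Out}(\Gamma_\ell)$ is bounded independently of $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\Lambda_0=\Lambda^\Gamma$, and let $\Lambda_1$ be spanned by the $(\gamma-1)\Lambda$ for $\gamma\in\Gamma$. By semisimplicity, $\Lambda_0\oplus\Lambda_1$ has finite index in $\Lambda$, and $\Lambda_1^\Gamma=0$. So for large $\ell$ we have $M\{\ell\}=M_0\oplus M_1$, where $M_i=\Lambda_i\otimes\QZl$, and $M_1[\ell]^\Gamma=0$. Both summands are $\Pi$-stable, because $\bar\Pi$ is normal. On $M_0$ the action factors through $\Gal(\bar k/k)$, so $\Pi_P$ and $\Pi$ have the same invariants there. If $P$ is exceptional, $\Pi_P$ must therefore fix a non-zero element of $M_1[\ell]$.

(2) We use Nori's theorem \cite[Theorem~5.1]{Nori}: for large $\ell$, the group $\Gamma_\ell\subset\mathbf G(\FF_\ell)$ contains the subgroup $\Gamma^+$ generated by the elements of order $\ell$ in $\mathbf G(\FF_\ell)$. This subgroup is the image of the $\FF_\ell$-points of the simply connected cover of $\mathbf G^0$. It is characteristic and of bounded index in $\Gamma_\ell$, it is perfect, and its centre $Z$ has bounded order. Moreover $\Gamma^+/Z$ is a product of boundedly many simple groups of Lie type, of bounded rank, over fields of bounded degree over $\FF_\ell$. By Steinberg's description of the automorphisms of such groups, $\mathrm{Out}(\Gamma^+/Z)$ has bounded order.

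An automorphism of $\Gamma_\ell$ which is trivial on $\Gamma^+/Z$ is trivial on $\Gamma^+$, by perfectness. If it is also trivial on $\Gamma_\ell/\Gamma^+$, it is given by a cocycle $\Gamma_\ell/\Gamma^+\to Z$. Hence $\#\mathrm{Aut}(\Gamma_\ell)\ll\#(\Gamma^+/Z)\le\#\mathrm{Inn}(\Gamma_\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
We allow $C$ to grow from line to line. If $P$ is $\ell$-exceptional, then $\Pi_P$ fixes some $\xi\in M\{\ell\}$ not fixed by $\Pi$. For large $\ell$ we may take $\xi\in M[\ell]$, by Lemma~\ref{lem:mono}. For each of the remaining $\ell$, we may take $\xi$ of order $\ell$ modulo $M\{\ell\}^\Pi$, and there are finitely many such classes. So it suffices to treat a single $\Pi$-orbit $O\subset M\{\ell\}$, of size $D$ with $2\le D\ll\ell^C$. It defines a connected \'etale cover $V\to U$, and we must count the points that lift to $V(k)$. If there are any, $V$ is geometrically connected, as we now assume.

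Choose $S$, independently of $\ell$, such that $X_U$ extends to a smooth proper scheme over $\sU=\{\Delta\ne0\}\subset\PP^m_{\fo_S}$. We may also suppose that $\sU$ is the complement of a relative normal crossings divisor in a smooth proper $\fo_S$-scheme. Then $V$ extends to a finite \'etale cover of $\sU[1/\ell]$. So does $V'$, the complement of the diagonal in $V\times_UV$.

For large $\ell$, let $k'$ be the fixed field of the kernel of $\Gal(\bar k/k)\to\mathrm{Out}(\Gamma_\ell)$. For the other $\ell$, let it be the field of constants of the Galois closure of $V$. Then $k'/k$ has bounded degree and is unramified away from $S$ and $\ell$, so its discriminant is $O(\ell^C)$. Each element of $\Gal(\bar k/k')$ lifts to some $g\in\Pi$ commuting with $\bar\Pi$ on $O$. Either $g$ acts trivially on $O$, or it has no fixed point, in which case its graph is a $g$-stable $\bar\Pi$-orbit in $O\times O$ off the diagonal. In both cases $g$ fixes a geometric component of $V'$.

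Let $\fp$ be a prime of norm $q$, away from $S$ and $\ell$, that splits completely in $k'$. Our covers are tame along the boundary by Abhyankar's lemma, so their compactly supported cohomology modulo $\fp$ agrees with that in characteristic zero \cite[Section~4.7]{Katz}. As $U(\mathbb C)$ has the homotopy type of a finite complex, the Betti numbers of a cover are at most a constant times its degree. Let $\nu(u)$ be the number of $\FF_\fp$-points of $V$ above $u\in\sU(\FF_\fp)$. The trace formula and Deligne's bounds, applied to $U$, $V$ and $V'$, give
\[
\sum_u(\nu(u)-1)=O(Dq^{m-1/2}),\qquad\sum_u\nu(u)(\nu(u)-1)\ge q^m-O(D^2q^{m-1/2}).
\]
So $\sum_u(\nu(u)-1)(\nu(u)-D)\ge q^m/2$ once $q\ge\ell^C$. The summand equals $D$ when $\nu(u)=0$, and is at most $0$ otherwise. Let $\Omega_\fp\subset\FF_\fp^n\setminus\{0\}$ be the cone over the points with $\nu(u)=0$. Its density $\omega_\fp$ in $\FF_\fp^n$ is therefore at least $1/4D$.

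The functions $f_\fp=\omega_\fp-1_{\Omega_\fp}$ are admissible. If $x\in\fo^n$ represents a point lifting to $V(k)$, then its reduction is not in $\Omega_\fp$, and so $f_\fp(x)\ge1/4D$.

Put $Q=B^{1-\theta}$. We may suppose that $Q$ exceeds any fixed power of $\ell$, since the proposition is otherwise trivial. A number field of bounded degree and discriminant $\mathfrak d$ has $\gg|\mathfrak d|^{-C}Q/\log Q$ primes of norm at most $Q$, provided that $Q\ge(2|\mathfrak d|)^C$ \cite[Theorem~3.1]{TZ}. All but $O(Q^{1/2})$ of them have degree one. Applying this to $k'$, we find $\gg\ell^{-C}Q/\log Q$ primes $\fp$ as above of norm at most $Q$. Lemma~\ref{lem:sieve}, with $\fr=\fo$, completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:generic}}\label{sec:proof}

Let $c$ be the constant of Theorem~\ref{thm:large}. By Proposition~\ref{prop:spec}, only $O(B^{m+\theta+(C+2)\eps})$ points of height at most $B$ are $\ell$-exceptional for some $\ell\le cB^\eps$. Let $P$ be any other point of height at most $B$. Each primary component of $\Br X_P$ then either comes from $A$ modulo constants, or is orthogonal to all of $X_P(\Ad)$. This proves Theorem~\ref{thm:generic}.

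Now assume (R), and suppose that such a point $P$ is counted by $N_{\Br}(B)$. Then the image of $X_P(\Ad)\to A^\vee$ misses $0$. Let $\alpha$, of prime order $\ell$, be given by Corollary~\ref{cor:surj}. There are finitely many possibilities for $\alpha$, and by (R) the set $I=\{i:\rho_{Z_i}(\alpha)\ne0\}$ is non-empty. After multiplying $B$ by a constant, $P$ has coordinates in $\bigcap_{i\in I}E(F_i,G_i)$. By Proposition~\ref{prop:power}, this set has $O(B^{m+\theta+\eps})$ elements, unless $\ell=2$ and $I$ is a single index with $F_i$ linear. In that case it has $O(B^{m+1/2})$ elements. This proves Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:sharp}}\label{sec:ex}

\begin{proof}[Proof of part \textup{(1)}]
We use Ch\^atelet surfaces modelled on Iskovskikh's example \cite{Isk}. Fix a finite place $w\nmid2$, an element $\varpi\in\fo$ with $w(\varpi)=1$, and $t_0\in\fo$ which is not a square modulo $w$. Let $t=x_1/x_0$, and consider
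\begin{equation}\label{eq:chat}
y^2-tz^2=fg,\qquad f=x^2-c,\quad g=1+f/\varpi,\quad c=\varpi\,\frac{t(t_0-1)}{t_0(t-1)} .
\end{equation}
Both $c$ and $c-\varpi$ have a simple pole at $t=1$, so $f$ and $g$ are irreducible over $K(\sqrt t)$. For a smooth projective model it follows that $A=\H^1(K,\Pic\Xg)$ has order $2$, and is generated by the quaternion algebra $\cA=(t,f)=(t,g)$; see \cite[Section~7.1]{Sk}.

Put $s=1/t$ and $z=sz'$. The equation becomes $y^2-sz'^2=fg$, which is smooth over the base near the generic point of $x_0=0$. Choose $X$ to compactify this model. Above $x_0=0$ lies a split divisor, the product of a line and the genus one curve $y^2=fg$. The residue of $\cA$ is $f$, which is not a square on this curve, even geometrically. So $(\star)$ and (R) hold.

Let $S$ contain the places dividing $2\varpi t_0(t_0-1)$ and those with $q_v\le5$. Suppose that $t\in k$ satisfies the following: $w(t-t_0)\ge2$; $t$ is a square at the other places of $S$; and $v(t)$ is even or positive for each $v\notin S$. We compute the invariants of $\cA$. It suffices to consider points of \eqref{eq:chat} with $fg\ne0$.

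Where $t$ is a local square, there are points and the invariant is $0$. This covers $S\setminus\{w\}$, and the places $v\notin S$ with $v(t-1)>0$. At the other places outside $S$, the element $c$ is integral, and $f$ is a square if $v(x)<0$. There are two cases.
\begin{itemize}
\item Suppose that $v(t)$ is even. Any $x$ with $v(x)<0$ gives a point. If $v(x)\ge0$, one of $f,g$ is a unit. So the invariant is always $0$.
\item Suppose that $v(t)$ is odd, so that $v(c)>0$. Then $f$ is a square if $v(x)\le0$, and $g$ is a square otherwise. So the invariant is always $0$. Since $q_v\ge7$, there is a unit $x$ for which $1+x^2/\varpi$ is a non-zero square modulo $v$, and this gives a point.
\end{itemize}
At $w$ we have $w(c)=1$ and $g\equiv x^2/\varpi\pmod{\varpi^2}$. If $w(x)\le0$, then $w(fg)$ is odd and there is no point. If $w(x)>0$, then $w(f)=1$ and the invariant is $1/2$; and $x=\varpi$ gives a point. So $\cA$ obstructs the Hasse principle.

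Take $P=[b^2:a:x_2:\dots:x_m]$, with $a,x_i\in\fo(B)$ and $b\in\fo(B^{1/2})$. The conditions on $t=a/b^2$ hold if $a,b$ are coprime, lie in suitable residue classes at the finite places of $S$, and $a$ is totally positive. Require also that each conjugate of $b$ have at least half the largest permitted size. M\"obius inversion gives $\gg B^{m+1/2}$ such vectors. They are primitive, and each point arises $O(1)$ times, since only finitely many units have bounded conjugates. Discarding the $O(B^m)$ points on a proper closed subset finishes the proof.
\end{proof}

For part (2) we need a smooth total space with integral fibres. We use the method of Godeaux and Serre, cutting down a quotient whose singular locus has high codimension; compare \cite{OR}.

\begin{proof}[Proof of part \textup{(2)}]
Let $\fg$ be the space of traceless $2\times2$ matrices over $\QQ$, so that $q^2$ is a scalar for $q\in\fg$. Fix a large integer $N$. Consider the following two rings.
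\begin{itemize}
\item The $\mathrm{PGL}_2$-invariants of $(q,u_1,\dots,u_N)\in\fg^{N+1}$, with $t=q^2$.
\item The $\mathrm{SL}_2$-invariants of $(q,(e_i),(v_i))\in\fg\times(\mathbb A^2)^N\times\mathbb A^N$, with $t^{-1}=q^2$. The action on the $v_i$ is trivial.
\end{itemize}
Give $q$ degree $0$ and the other variables degree $1$. Over $\QQ[t,t^{-1}]$, each is the ring of functions of $v\in\mathbb A^N$ and an $N\times N$ matrix $(h_{ij})$ of rank at most one, Hermitian for the extension given by $\sqrt t$. In the first case, write $u_i=v_iq+u_i'$ with $u_i'$ anticommuting with $q$, put $h_{ij}=u_i'u_j'$, and identify $q$ with $\sqrt t$. In the second, put $h_{ij}=\det(e_i,qe_j)+t^{-1/2}\det(e_i,e_j)$. To check the assertion, adjoin $\sqrt t$ and diagonalise $q$. Its stabiliser is then a torus, acting with opposite weights on coordinates $a_i$ and $b_i$, and the invariants are generated by the $v_i$ and the $a_ib_j$.

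Gluing and taking $\mathrm{Proj}$, we obtain a projective variety $V\to\PP^1$ of dimension $3N-1$. In each chart, the variables other than $q$ form a $3\times N$ matrix. Let $V^\circ\subset V$ be the open set where it has rank $3$. The two definitions agree on the overlap, where both say that $(v_i),(a_i),(b_i)$ are independent. The complement of $V^\circ$ has dimension at most $2N+O(1)$. Over $V^\circ$, the quotient maps are torsors under $\mathrm{PGL}_2\times\Gm$ and $\mathrm{SL}_2\times\Gm$, since these act on the matrix as subgroups of $\mathrm{GL}_3$. Hence $V^\circ$ is smooth and has geometrically integral fibres. For $t\ne0,\infty$ the fibres are smooth and simply connected.

On $V^\circ\setminus V_\infty$, the $\mathrm{PGL}_2$-torsor gives the Azumaya algebra $\cA=(t,h_{11}/v_1^2)$. By Sansuc's exact sequence for a torsor \cite[Proposition~6.10]{Sansuc}, the geometric Picard and Brauer groups of $V^\circ\setminus V_\infty$ are the character group $\ZZ$ and the Picard group $\ZZ/2$ of $\mathrm{PGL}_2\times\Gm$. The residue of $\cA$ along $V_\infty$ is given by $\det(e_1,qe_1)$. This is not a square geometrically, because the entry $q_{21}$ is not a square on the cone $q_{11}^2+q_{12}q_{21}=0$. So $\Br\bar V^\circ=0$, and $\Pic\bar V^\circ$ has a basis consisting of $\OO(1)$ and a fibre.

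Let $X\subset V^\circ$ be a threefold cut out of $V$ by general hypersurfaces of large even degree. It is smooth and projective. By Bertini's theorem, its fibres at $0$ and $\infty$ are geometrically integral. A dimension count shows that the other fibres have only isolated singularities. They are connected, so they too are geometrically integral. Thus (B1)--(B3) hold.

The Lefschetz theorem for smooth quasi-projective varieties \cite[Part~II, 1.2]{GM} says that a general linear section of dimension $r$ has the same homotopy groups as the ambient variety in degrees below $r$. So $X$ and its general fibre are simply connected, and $\H^2(\bar X,\mmu)=\H^2(\bar V^\circ,\mmu)=\Pic\bar V^\circ\otimes\QZ$. It follows that $\Br\bar X=0$ and $\Pic\bar X=\Pic\bar V^\circ$. This gives $(\star)$, (B4) and (B5).

We impose two further conditions, both compatible with genericity. Rational points of $V^\circ$ at which $t$ is a non-zero square are Zariski dense. So we may ask that $X$ contain one, lying on a smooth fibre. Next, the fibre $V^\circ_{-1}$ has a real point with $h_{11}<0$, where $\cA$ is non-trivial. Let the first hypersurface agree on $V_{-1}$ with a small sphere about this point, multiplied by a definite form. Let the others meet it transversely at a real point of $V_{-1}$. As the degree is large, this is independent of the first condition. After a small general rational perturbation preserving the first condition, there is an interval $I$ around $-1$ such that, for $t\in I$, the set $X_t(\mathbb R)$ is non-empty and $\cA$ has invariant $1/2$ on it.

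Choose $S\ni2$ such that, for $p\notin S$, every smooth fibre has a $\QQ_p$-point, and $\cA$ vanishes on $X_t(\QQ_p)$ whenever $t\in\ZZ_p$. This is possible by (B2), the Lang--Weil estimate and spreading out. Let $t_1$ be the coordinate of our rational point, and fix an integer $b_0\ge1$ with $b_0^2t_1\in\ZZ$. Add the prime factors of $b_0$ to $S$.

Now take $t=a/(b_0b)^2\in I$, where $b\notin S$ is prime, $a$ is a non-zero square modulo $b$, and $t$ is sufficiently close to $t_1$ at each prime of $S$. Then $X_t$ is everywhere locally soluble. At each prime, $t$ is either a local square, or integral with the prime outside $S$. So the only non-zero invariant of $\cA$ is the real one, and $\cA$ obstructs the Hasse principle. The class $\cA$ is split by $\sqrt t$, so it comes from $\H^1(K,\Pic\Xg)$.

For each large $b$, the conditions allow a positive proportion of the residue classes for $a$, to a modulus $O(b)$, in an interval of length $\asymp b^2$. Summing over the primes $b$ up to a small multiple of $B^{1/2}$ gives $\gg B^{3/2}/\log B$ fibres of height at most $B$.
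\end{proof}

\end{document}
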